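\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\br}[1]{\overline{#1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\AF}{\mathbb{A}}
\newcommand{\MS}{\mathbb{S}}
\newcommand{\Sph}{S^0_{K(n)}}
\newcommand{\Sh}{\mathit{Sh}}
\newcommand{\TAF}{\mathit{TAF}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Dr}{Dr}
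\DeclareMathOperator{\GH}{GH}

\begin{document}

\title[Splitting the $K(n)$-local sphere]{Splitting the $K(n)$-local sphere off Hecke invariant topological automorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Behrens and Lawson built spectra $Q_U(K^{p,S})$ from topological automorphic forms and the Hecke correspondences at a set of primes $S$, and proposed them as approximations to the $K(n)$-local sphere. We prove that at every height $n\ge 2$, for $p>2n$ and $2p>n^2+1$, the $K(n)$-local sphere is a retract of the $K(n)$-localization of this spectrum when $S$ consists of all primes other than $p$. Modulo any power of $p$ a finite set $S$ suffices, and integrally no finite set does. We deduce the splitting from an injectivity theorem for the cohomology of definite unitary groups over $\QQ$. This in turn follows from a reciprocity law on the Hecke quotient of a Shimura variety.
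\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Background and motivation}

Fix a prime $p$ and a height $n$. Write $E_n$ for Morava $E$-theory over $\br{\FF}_p$, $\MS_n$ for the Morava stabilizer group, and $Gal$ for the Galois group of $\FF_p$. Devinatz and Hopkins \cite{DH} identified the $K(n)$-local sphere $\Sph$ with $(E_n^{h\MS_n})^{hGal}$. At height one, the profinite group may be traded for a discrete group of isogenies, and the outcome is the $J$ spectrum.

Behrens and Lawson \cite{BL} proposed a way to make this trade at all heights. Their input is a Shimura datum of signature $(1,n-1)$, a level $K^p=\prod_{\ell\ne p}K_\ell$, and a set $S$ of primes with $p\notin S$. Taking homotopy fixed points for the Hecke action at $S$ on topological automorphic forms, they obtain a spectrum $Q_U(K^{p,S})$. For $S=\{\ell\}$ they resolve it by finitely many $\TAF$ spectra. When $S$ contains every prime except $p$, it is denoted $Q_U$.

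Let $\Gamma\subset\MS_n$ be the group of prime-to-$p$ quasi-isometries of a height $n$ point of the Shimura stack, and let $\Gamma(K^{p,S})$ be its intersection with $K^{p,S}$. The main $K(n)$-local theorem of \cite[Sec.~14.5]{BL} is an equivalence
\begin{equation}\label{eq:BL}
Q_U(K^{p,S})_{K(n)}\simeq\Bigl(\prod_{[g]}E_n^{h\Gamma(gK^{p,S}g^{-1})}\Bigr)^{hGal},
\end{equation}
where $[g]$ runs over a finite set of double cosets.

The case for regarding (\ref{eq:BL}) as an approximation to $\Sph$ rests on density. The group $\Gamma$ is dense in $\MS_n$, and Naumann \cite{Na} showed that in many cases one prime $\ell$ already gives a dense subgroup. Density implies that restriction from $\MS_n$ is bijective on $H^0$ and injective on $H^1$. But $\MS_n$ has dimension $n^2$, and the comparison with the sphere was left open in \cite{BL}. For the modular analog at height two, Behrens \cite{B1} conjectured that one prime $\ell$ accounts for half of the sphere, and proved this for $p=3$, $\ell=2$. He also showed that for $p\ge5$ this spectrum detects the divided $\beta$ family \cite{B2}.

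\subsection{Subject matter of this paper}

We show that, at every height, nothing is lost in passing from $\Sph$ to $Q_U$ when $p$ is large.

\begin{thm*}[Theorem~\ref{thm:retract}, Proposition~\ref{prop:finite}]
Let $n\ge2$, $p>2n$ and $2p>n^2+1$. For every Shimura datum and level $K^p$ as above, the following hold.
\begin{enumerate}
\item The unit $\Sph\to(Q_U)_{K(n)}$ admits a retraction.
\item For each $m$ there is a finite set $S$ such that
$$\Sph/p^m\to Q_U(K^{p,S})_{K(n)}/p^m$$
admits a retraction.
\item For no finite set $S$ does $\Sph\to Q_U(K^{p,S})_{K(n)}$ admit a retraction.
\end{enumerate}
\end{thm*}

The hypothesis reads $p\ge5$ for $n=2$ and $p\ge 7$ for $n=3$. For $n\ge4$ it is the usual range in which sparseness forces the $K(n)$-local Adams--Novikov spectral sequence to collapse. One motivation in \cite{BL} was the detection of Greek letter elements. By (1), $Q_U$ detects every element of the stable stems which is nonzero $K(n)$-locally.

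The topology is a short deduction from the following arithmetic statement.

\begin{thm*}[Theorem~\ref{thm:coh}]
Let $n\ge 2$, $p>2n$ and $2p>n(n-2)$. For each $m$ there is a finite set $S_m$ such that, for all $S\supseteq S_m$ and all discrete $\ZZ/p^m[\MS_n]$-modules $M$, the restriction
$$H^*_c(\MS_n,M)\to H^*(\Gamma(K^{p,S}),M)$$
is split injective in all degrees.
\end{thm*}

One would like to have the splitting at every prime. We do not decide this for primes below the stated bounds, and we do not determine the complementary summand.

\subsubsection*{The method}

By Poincar\'e duality, the problem is to show that the top class of $\MS_n$ survives on $\Gamma$. The unitary group in question is compact at infinity, so there is no locally symmetric manifold to supply a cycle. We prove instead that a product of \'etale Chern classes, of degrees $3,5,\ldots,2n-1$, is nonzero. The proof is an induction on the number of factors, carried out for all definite inner forms at once.

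Suppose that such a product vanishes. We pull a null-homotopy back to a Shimura variety by Drinfeld uniformization. Its failure to be Galois invariant is a cocycle, which we study at three kinds of places. At $p$ it is controlled by the cohomology of Drinfeld's space. At certain auxiliary places it ramifies, with residue a shorter product. At one further place $\mf q$, its value on Frobenius dies at level $q$, and we show that such classes die on a further inner form. Global reciprocity then forces the shorter product to vanish on that inner form.

\subsubsection*{Earlier ideas}

The auxiliary places are chosen in the manner of Taylor and Wiles. Venkatesh \cite{Ve} used the classes of $GL_n(\FF_v)$ at such places, together with \'etale Chern classes, to study the trivial representation for groups over imaginary quadratic fields. Moving between inner forms by reducing a Shimura variety at different primes goes back to Ribet \cite{Ri}. Proposition~\ref{prop:frob} extends to all degrees an argument of Ihara \cite{Ih} for coverings of modular curves. Lemma~\ref{lem:residue} is a tame analog of a formula of Petrov and Pan \cite{PP}. The role of the Lefschetz operator in Proposition~\ref{prop:lefschetz} is related to its role in the work of Dat \cite{Dat}. Our main geometric tool is Zhang's Igusa stack \cite{Zh}.

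\subsection{Organization of this paper}

In Section~\ref{sec:classes} we define the characteristic classes. In Section~\ref{sec:shimura} we introduce the Shimura varieties and study the action of inertia groups on their cohomology. Section~\ref{sec:HT} treats the place $\mf q$. The induction is carried out in Section~\ref{sec:induction}. In Section~\ref{sec:Kn} we prove the theorems stated above.

\section{Characteristic classes}\label{sec:classes}

\subsection{Initial data}

Throughout, $n\ge2$ and $p>2n$. Our notation is as follows.
\begin{align*}
F&=\text{an imaginary quadratic field in which $p=uu^c$ splits},\\
\mf p&=u^c,\\
\Lambda&=\ZZ/p^m,\quad m\ge1,\\
\mc G_k&=\text{the absolute Galois group of a field $k$},\\
I_{\mf p}\subset\mc G_{F_{\mf p}}&=\text{the inertia and decomposition groups at $\mf p$ in $\mc G_F$},\\
\chi&=\text{the $p$-adic cyclotomic character}.
\end{align*}
Cohomology has coefficients in $\Lambda$ unless we say otherwise. Each place of $F$ that we name comes with an extension to $\br F$. We trivialize Tate twists over $\br F$ by fixing a primitive $p^m$th root of unity.

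\begin{defn}
A \emph{definite group} is the similitude group $J/\QQ$ of a pair $(D,\dag)$, where $D$ is a central simple $F$-algebra of dimension $n^2$ with $\inv_uD=1/n$, and $\dag$ is a positive involution of the second kind. We write $J^1$ for the subgroup on which the similitude norm and the reduced norm $\Nrd$ are trivial.
\end{defn}

A \emph{level} for $J$ consists of a finite set $\Sigma$ of primes, containing $2$, $p$ and all primes at which $F$ or $J$ ramifies, and a compact open subgroup $K=\prod_{v\notin\Sigma}K_v$ of $J(\AF^{\Sigma,\infty})$ with every $K_v$ hyperspecial. We enlarge $\Sigma$ by dropping factors from $K$.

Let $Y$ be the homotopy orbit space of $J(\QQ)$ acting on the set $J(\AF^{\Sigma,\infty})/K$. It is a finite union of classifying spaces of $\Sigma$-arithmetic groups, and its cohomology is finite in each degree. Homology commutes with directed unions of groups, and $\Lambda$ is self-injective. Hence a nonzero class in $H^*(J(\QQ))$ is nonzero on $Y$ once $\Sigma$ is large enough.

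A place $\mf v$ of $F$ is \emph{auxiliary} if it lies over a split prime $v\notin\Sigma$ such that $p^m$ exactly divides $v-1$. It determines an isomorphism $K_v\cong GL_n(\ZZ_v)\times\ZZ_v^\times$, the first factor lying in $D_{\mf v}^\times$. Classes in $H^*(GL_n(\FF_v))$ may therefore be pulled back to $Y$.

\subsection{Odd Chern classes}

Let $V$ be a representation of a group $\Delta$ over a field $k$ of characteristic different from $p$. It has \'etale Chern classes in $H^{2i}(\Delta\times\mc G_k,\Lambda(i))$ \cite{So}. Let $s_i(V)$ be the sum of the $i$th powers of the Chern roots. Given $\sigma\in\mc G_{k(\mu_{p^m})}$, restrict along the map $\ZZ\to\mc G_k$ sending $1$ to $\sigma$, and write
$$s_i(V)=\br s_i(V)+\phi\cdot x_i(V,\sigma),\qquad x_i(V,\sigma)\in H^{2i-1}(\Delta).$$
Here $\phi$ is the standard generator of $H^1(\ZZ)$. We need two cases:
\begin{align*}
x_i(\sigma)&=\tfrac1n\,x_i(D,\sigma)\in H^{2i-1}(J(\QQ)), && k=F,\\
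x_{i,\mf v}&=x_i(\FF_v^n,\mathrm{Frob})\in H^{2i-1}(GL_n(\FF_v)), && k=\FF_v,\ \text{$\mf v$ auxiliary}.
\end{align*}

\begin{lem}\label{lem:chern}$\quad$
\begin{enumerate}
\item The map $\sigma\mapsto x_i(\sigma)|_Y$ is a continuous $\mc G_F$-equivariant homomorphism $\mc G_{F(\mu_{p^m})}\to H^{2i-1}(Y)(i)$.
\item If $\Phi$ is a Frobenius element at an auxiliary place $\mf v$, then $x_i(\Phi)=x_{i,\mf v}$ on $Y$.
\item If $\sigma\in\mc G_{F_{\mf p}}$, then $x_i(\sigma)|_{J^1(\QQ)}$ is the restriction of a continuous class on $J^1(\QQ_p)$.
\item For $2\le i\le n$, the pullback of $x_i(\sigma)$ to $F^\times\times J^1(\QQ)$ comes from the second factor.
\end{enumerate}
\end{lem}

\begin{proof}
The value of $x_i(\sigma)$ on a cycle $z$ is the value at $\sigma$ of the slant product of $s_i(D)/n$ with $z$. This slant product is a $\mc G_F$-invariant element of $H^1(F(\mu_{p^m}),\Lambda(i))$, which gives (1).

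For (2), note that $D_{\mf v}$ is a sum of $n$ copies of the standard representation. Its Chern classes for $GL_n(\ZZ_v)$ extend over $\ZZ_v$, and so may be computed over $\FF_v$.

For (3), apply the projective bundle formula to the rigid analytic space $\PP(D_{\mf p})$, with its continuous action of $J^1(\QQ_p)$. This defines Chern classes in $H^{2i}_c(J^1(\QQ_p)\times\mc G_{F_{\mf p}},\Lambda(i))$ which restrict to the algebraic ones.

For any representation over $F$, the class $\br s_a$ is a $\mc G_F$-invariant element of $H^{2a}(\Delta)(a)$. It vanishes for $1\le a\le n$, because $\chi^a$ is nontrivial modulo $p$. So $s_a$ is a multiple of $\phi$. On $F^\times\times J^1(\QQ)$ our representation is $\mc L\otimes D$ for a character $\mc L$ of $F^\times$, and
$$s_i(\mc L\otimes D)=\sum_a\tbinom ia\,s_1(\mc L)^{i-a}s_a(D).$$
Since $\phi^2=0$ and $i\ge2$, only the term $a=i$ survives. This proves (4).
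\end{proof}

\subsection{Finite general linear groups}

Let $\mf v$ be auxiliary, and let $T\subset GL_n(\FF_v)$ be the diagonal torus. Write $t_j+\phi a_j$ for the first Chern class of its $j$th coordinate. By Kummer theory, $t_j$ and $a_j$ come from generators of $H^2(\FF_v^\times)$ and $H^1(\FF_v^\times)$. Thus $H^*(T)$ is polynomial on the $t_j$ and exterior on the $a_j$, and the Bockstein of $a_j$ is a fixed unit times $t_j$. We have
\begin{equation}\label{eq:torus}
x_{i,\mf v}|_T=i\sum_j a_jt_j^{i-1}.
\end{equation}
As $p>n$, the torus contains a Sylow $p$-subgroup. Hence $H^*(GL_n(\FF_v))$ injects into the symmetric elements of $H^*(T)$.

\begin{lem}\label{lem:acyclic}
Let $\mc F$ be the homotopy fiber of
$$(x_{2,\mf v},\ldots,x_{n,\mf v})\colon BSL_n(\FF_v)\to\prod_{i=2}^nK(\Lambda,2i-1).$$
Then $\widetilde H_j(\mc F,\FF_p)=0$ for $j<2p$.
\end{lem}

\begin{proof}
The Sylow $p$-subgroup of $SL_n(\FF_v)$ is abelian. So $H^*(SL_n(\FF_v),\FF_p)$ is the ring of invariants of the symmetric group in the cohomology of the diagonal torus. Since $p>n$, this is the free graded commutative algebra on $\sum a_jt_j^{i-1}$ and $\sum t_j^i$ for $2\le i\le n$ (compare \cite{Qu}). Up to units, these are the classes $x_{i,\mf v}$ and their Bocksteins.

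The cohomology of the target is free on the fundamental classes and their Bocksteins through degree $2p$, as the first reduced power has degree $2p+1$. The map is therefore a mod $p$ homology isomorphism through degree $2p$. Its target is simply connected, and the Serre spectral sequence gives the claim.
\end{proof}

\subsection{Elements of the inertia group}

Let $\mc N$ be the kernel of $\chi\colon I_{\mf p}\to\Lambda^\times$. Call a finite quotient of $\mc N$ \emph{positive} if its kernel is normal in $I_{\mf p}$ and it has an $I_{\mf p}$-stable normal series with factors among $\FF_p(1),\ldots,\FF_p(n)$. Let $\mc N^+$ be the intersection of the kernels of all positive quotients.

For $2\le i\le n$, local duality and the Euler characteristic formula show that $H^1(F_{\mf p},\Lambda(i))$ and $H^1(F_{\mf p},\Lambda(1-i))$ are free of rank one over $\Lambda$. Choose dual generators $\gamma_i$ and $\alpha_i$. They restrict to surjective homomorphisms $\mc N\to\Lambda$. Indeed, their reductions modulo $p$ are nonzero, and the abelian group $\mc G_{F_{\mf p}}/\mc N$ has no cohomology with coefficients in a nontrivial mod $p$ character. We also have a surjection
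$$\lambda=(\chi-1)/p^m\colon\mc N\to\FF_p.$$
A group is not a union of two proper subgroups. We may therefore fix elements
\begin{equation}\label{eq:sigma}
\sigma_i\in\mc N\quad\text{with}\quad\gamma_i(\sigma_i)\in\Lambda^\times,\quad\lambda(\sigma_i)\ne0\qquad(2\le i\le n).
\end{equation}

\begin{lem}\label{lem:g}
For $2\le k\le n$ there is an element $g\in\mc N^+$ with $\lambda(g)\ne0$, $\alpha_k(g)=1$, and $\alpha_i(g)=0$ for $i\ne k$.
\end{lem}

\begin{proof}
Since $2n\le p-1$, the $I_{\mf p}$-modules $\FF_p(1-n),\ldots,\FF_p(n)$ are pairwise distinct. The equivariant map
$$(\lambda,\alpha_2,\ldots,\alpha_n)\colon\mc N\to\FF_p\times\prod_{i=2}^n\Lambda(1-i)$$
is onto each factor, and the factors have no common constituent, so it is onto. The quotient of the target by the image of $\mc N^+$ is a quotient of a positive quotient. Its constituents are of the form $\FF_p(a)$ both with $1\le a\le n$ and with $1-n\le a\le0$, so it is zero.
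\end{proof}

\section{Hecke quotients of Shimura varieties}\label{sec:shimura}

\subsection{Changing the inner form}\label{sec:inner}

Let $J$ be a definite group. Choose distinct primes $\ell,r\ne p$ which split in $F$ and at which $D$ splits, and places $\mf l,\mf r$ above them. Inner forms of $J$, or equivalently $F$-algebras of the same degree with an involution of the second kind, are determined by their localizations. The only constraint on the localizations is a parity condition for $n$ even \cite[Sec.~2]{Cl}. The parity changes when the signature moves by one, and when a local invariant at a split prime moves by $1/n$.

There is therefore a PEL datum of signature $(1,n-1)$, with algebra $B$ and similitude group $G$, such that
\begin{align*}
G(\AF^{\ell,\infty})&=J(\AF^{\ell,\infty}),& \inv_{\mf l}B&=1/n,& \inv_wB&=-\inv_wD\quad(w\nmid\ell).
\end{align*}
In particular $\inv_{\mf p}B=1/n$. There is also a definite group $J'$ which agrees with $G$ at the primes other than $r$, and whose algebra has invariant $1/n$ at $\mf r$. We call $J'$ a \emph{successor} of $J$.

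Let $\Sh$ be the tower of Shimura varieties for $G$ over $F$. These are smooth and projective of dimension $n-1$. If $A$ is the universal abelian variety, the summand $\Lie A^+$ of $\Lie A$ on which the two actions of $F$ agree has rank $n$. Fix a level with $\ell,r\in\Sigma$. It serves for all three groups, and we define
$$X=[\Sh/G(\AF_\Sigma)K],\qquad h=\tfrac1n\,c_1(\Lie A^+)\in H^2(X,\Lambda(1)).$$
The class $h$ is defined because $\Lie A^+$ is functorial in quasi-isogenies.

A \emph{coefficient complex} is a bounded complex $W$ of $\Lambda$-modules, with finite free cohomology and an action of a finite quotient of $K$. The complex $R\Gamma(X_{\br F},W)$ is the smooth cohomology of $G(\AF_\Sigma)K$ with values in $R\Gamma(\Sh_{\br F},W)$. Using the building of $G(\AF_\Sigma)$ as in \cite[Sec.~13.2]{BL}, one may replace $X$ by a finite diagram of Shimura stacks. These have smooth proper models away from $\Sigma$. So $H^j(X_{\br F},W)$ is a finite $\mc G_F$-module, unramified outside $\Sigma$ and the primes $v$ for which $K_v$ acts on $W$. At a finite place we compute it on the associated analytic v-stack.

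\subsection{Uniformization}

Let $\Omega$ denote Drinfeld's symmetric space of dimension $n-1$, and let $\breve F_w$ be the completed maximal unramified extension of $F_w$. We use the following form of the uniformization theorems \cite[Ch.~6]{RZ}, \cite{Va}, \cite{GH}.

\begin{thm}[Drinfeld, Rapoport--Zink, Gross--Hopkins]\label{thm:unif}$\quad$
\begin{enumerate}
\item For $w=\mf l$ or $\mf p$ there is an inner form $J_w$ of $G$, with $J_{\mf l}=J$, such that over $\breve F_w$
$$X\cong[J_w(\QQ)\backslash(\Omega\times G(\AF^{\Sigma,\infty})/K)].$$
\item Over $\breve F_{\mf r}$, the basic locus of $X$ is
$$[J'(\QQ)\backslash(\PP^{n-1}\times G(\AF^{\Sigma,\infty})/K)],$$
and $\Lie A^+$ restricts to $\mc O(1)^n$ on $\PP^{n-1}$.
\end{enumerate}
These descriptions are compatible with shrinking $K$.
\end{thm}

Here the Drinfeld tower and the Lubin--Tate tower have been divided by the whole local group, which leaves their period domains $\Omega$ and $\PP^{n-1}$.

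Let $Y$ and $Y'$ be the spaces attached to $J$ and $J'$. Part (1) gives a pullback map
$$\Dr\colon H^*(Y)\to H^*(X_{\br F}).$$
By the Leray--Hirsch theorem, the geometric cohomology of the stack in (2) is free over $H^*(Y')$ on $1,h,\ldots,h^{n-1}$. Restricting to it and taking the coefficient of $h^i$ gives
$$\GH_i\colon H^*(X_{\br F})\to H^{*-2i}(Y'),\qquad 0\le i<n.$$
Define the \emph{transfer} to the successor by
$$\theta\colon H^*(Y)\to H^*(Y'),\qquad\theta(c)=\GH_{n-1}(h^{n-1}\Dr(c)).$$
If $c$ is pulled back from a finite quotient of $K$, then
\begin{equation}\label{eq:linear}
\Dr(c)=c,\qquad\GH_i(h^ic)=c,\qquad\theta(c)=c.
\end{equation}
For $K'$ open and normal in $K$, the same constructions at level $K'$ give morphisms in the derived category of $\Lambda[K/K']$-modules. Taking derived invariants recovers the maps at level $K$.

\subsection{Inertia at $\mf p$}

\begin{lem}\label{lem:ordinary}
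For every coefficient complex $W$, the group $\mc N^+$ acts trivially on $H^j(X_{\br F},W)$.
\end{lem}

\begin{proof}
Over $\breve F_{\mf p}$, the stack $X$ is a union of quotients $[\Omega/\Delta]$ with $\Delta$ discrete, and $W$ comes from $B\Delta$. Colmez, Dospinescu and Nizio\l{} \cite{CDN} show that the geometric cohomology $H^b(\Omega,\ZZ_p(b))$ is torsion free, has trivial Galois action, and vanishes for $b\ge n$.

Filter the cohomology complex of $\Omega$ by its truncations. This gives $M=H^j(X_{\br F},W)$ an increasing filtration $M_0\subseteq\cdots\subseteq M_{n-1}=M$, with $I_{\mf p}$ acting on $\mathrm{gr}_bM$ by $\chi^{-b}$. The group $\mc N$ acts trivially on the graded pieces. Its image in $\mathrm{Aut}(M)$ thus has a normal series whose $a$th factor embeds in
$$\bigoplus_b\Hom(\mathrm{gr}_bM,\mathrm{gr}_{b-a}M),\qquad1\le a<n.$$
On this module $I_{\mf p}$ acts by $\chi^a$. The image of $\mc N$ is therefore a positive quotient.
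\end{proof}

\subsection{Inertia at an auxiliary place}

Let $\mf v$ be auxiliary, let $R=W(\br\FF_v)$, and let $\mc X/R$ be the smooth model of $X$. Purity and smooth proper base change give a residue map
$$\partial\colon H^j(\mc X_{R[1/v]})\to H^{j-1}(\mc X_{\br\FF_v})\cong H^{j-1}(X_{\br F}).$$

\begin{lem}\label{lem:residue}
For $2\le i\le n$, the class $\partial x_{i,\mf v}$ is a unit multiple of $h^{i-1}$.
\end{lem}

\begin{proof}
Let $\mc B/R$ be the stack of $1$-truncated Barsotti--Tate groups of height $n$ which have dimension one in characteristic $v$. It is smooth, with generic fiber $BGL_n(\FF_v)$ \cite[Sec.~1.3]{Lau}. The group $A[\mf v]$ is a sum of $n$ copies of such a group, so we have a map $\mc X\to\mc B$. The class $x_{i,\mf v}$ comes from the generic fiber of $\mc B$. In characteristic $v$, the class $h$ comes from the first Chern class of the Lie algebra on the special fiber $\mc B_s$, which we also call $h$. Residues commute with maps of smooth $R$-stacks, so it is enough to prove the formula on $\mc B$.

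The action of $T$ on $\mu_v\times(\ZZ/v)^{n-1}$ defines a map $o\colon BT_R\to\mc B$. Over $R[1/v]$ it pulls $a_1$ back to $a_1+\kappa$, where $\kappa$ is given by the Galois action on $\mu_v$. It preserves the other $a_j$, and it preserves all $t_j$ because $H^2(R[1/v])=0$. Adjoining $\mu_v$ is totally ramified of degree $v-1$, so $\partial\kappa$ is a unit. By (\ref{eq:torus}), $o^*\partial x_{i,\mf v}$ is a unit multiple of $t_1^{i-1}$. We also have $o^*h=\pm t_1$.

It remains to see that $o^*\colon H^*(\mc B_s)\to H^*(T)$ is injective. After perfection, which does not change \'etale cohomology, $\mc B_s$ is the stack of $1$-truncated displays \cite[Thms.~A, B]{Lau}. Such an object is a vector bundle $M$ of rank $n$, with subbundles $M_1$ and $M_0$ of ranks $1$ and $n-1$, and isomorphisms
$$M_1^{(v)}\cong M/M_0,\qquad(M/M_1)^{(v)}\cong M_0.$$
The choices of complements to $M_1$ and $M_0$ form an affine bundle. With these choices, the data amount to an isomorphism $M^{(v)}\cong M$, a line $M_1\subset M$, and a complement to it. The isomorphism is the same as a $GL_n(\FF_v)$-torsor, and forgetting the complement is again an affine bundle. Hence
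$$H^*(\mc B_s)\cong H^*([\PP^{n-1}/GL_n(\FF_v)])=\bigoplus_{k<n}H^*(GL_n(\FF_v))\,h^k.$$
Under $o$, the torsor is the sum of the coordinate characters of $T$, up to duality. An element of the kernel of $o^*$ therefore gives a relation $\sum_{k<n}\rho_kt_1^k=0$ with each $\rho_k\in H^*(T)$ symmetric. By symmetry, $\sum\rho_kt_j^k=0$ for all $j$. The Vandermonde determinant of the $t_j$ is not a zero divisor in $H^*(T)$, so every $\rho_k$ is zero.
\end{proof}

\section{The Hodge--Tate period map}\label{sec:HT}

\subsection{The Igusa stack}

Fix an auxiliary place $\mf q$ over a prime $q$, and write $K=K_qK^q$. Varying the level at $q$ gives a tower
$$X(q^\infty)\to X(q)\to X\to X[1/q].$$
Its terms are defined by replacing $K_q$ with the trivial group, the principal congruence subgroup, $K_q$ itself, and $G(\QQ_q)$. We define $Y(q)$ and $Y[1/q]$ in the same way. The first map is a pro-$q$ torsor, so it is injective on cohomology.

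Let $C$ be a completed algebraic closure of $F_{\mf q}$. In this section the stacks above are taken over $C$, and all v-stacks are over $\br\FF_q$. An element of the Weil group is made $\br\FF_q$-linear by composing it with a power of the absolute Frobenius. This does not change its action on cohomology.

Let $\Bun$ be the stack of $G$-bundles on the Fargues--Fontaine curve at $q$ \cite{FS}. We suppress the similitude factor and treat these as vector bundles of rank $n$. Put $\PP=\PP^{n-1}_C$. A line $L\subset C^n$ determines a modification $\mc O^n\subset\mc E_L$ of colength one, and this defines a map $\PP\to\Bun$. If the smallest $\QQ_q$-rational subspace containing $L$ has dimension $k$, then
$$\mc E_L\cong\mc O(1/k)\oplus\mc O^{n-k}.$$

\begin{thm}[Zhang {\cite[Thm.~1.3]{Zh}}; see also {\cite[Sec.~8.4]{DHKZ}}]\label{thm:igusa}
There is a small v-stack $\mc I$ and a cartesian square
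$$\xymatrix{
X(q^\infty)\ar[r]^-{\pi_{HT}}\ar[d]&\PP\ar[d]\\
\mc I\ar[r]&\Bun.}$$
It is equivariant for $G(\QQ_q)$ and for the Weil group of $F_{\mf q}$, both acting trivially on the lower row. It is the quotient by $G(\AF_\Sigma)K^q$ of a similar square for $\Sh$. In the square for $\Sh$, the complex $R\pi_{HT*}\Lambda$ descends to $\Bun$.
\end{thm}

The good reduction locus of \cite{Zh} is everything here, since $\Sh$ is projective. The Hodge--Tate sequence of $A$ shows that, on $X(q^\infty)$, the class $h$ is the pullback of the hyperplane class of $\PP$, up to sign.

\subsection{Frobenius on Hecke invariant classes}

\begin{prop}\label{prop:frob}
Let $W$ be a coefficient complex on which $K_q$ acts trivially, and let $\Phi$ be a Frobenius element at $\mf q$. For every $y\in H^j(X[1/q],W)$, the class $\Phi y-y$ vanishes on $X(q^\infty)$.
\end{prop}

\begin{proof}
Let $\mc H\to\Bun\times\Spd C$ be the projective bundle which classifies subsheaves $\mc E'\subset\mc E$ of colength one at the given untilt. The stack $[\PP/G(\QQ_q)]$ is the open part of $\mc H$ where $\mc E'$ is trivial. Both are cohomologically smooth over $\Bun\times\Spd C$. Let
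$$\mc K\to\br{\mc K}$$
be the induced map of relative homology complexes $f_!f^!\Lambda$, with $\br{\mc K}$ belonging to $\mc H$. Pullback from $\Bun$ to $\Bun\times\Spd C$ is an equivalence on derived categories \cite[Cor.~V.2.3]{FS}. We may thus regard this as a map of complexes on $\Bun$ with an action of the Weil group.

The complex $W$ descends to $\mc I$, and pullback from $\mc I$ to $\mc I\times\Spd C$ is fully faithful \cite[Thm.~19.5]{Sch}. Theorem~\ref{thm:igusa} and base change give
$$R\Gamma(X[1/q],W)=R\Hom_{\mc I}(\mc K,W),$$
with the Weil group acting through $\mc K$. Restriction to $X(q^\infty)$ is composition with the class $s\in H^0(\PP,\mc K)$ of the tautological section $\PP\to[\PP/G(\QQ_q)]$. So it suffices to show that $\Phi s=s$.

The powers of the first Chern class of $\mc E/\mc E'$ give an equivariant isomorphism $\br{\mc K}\cong\bigoplus_{i<n}\Lambda(i)[2i]$. Since $q\equiv1\bmod p^m$, the element $\Phi$ acts on $\br{\mc K}$ as the identity. Let $\mc Q$ be the cone of $\mc K\to\br{\mc K}$. We are reduced to proving that $H^{-1}(\PP,\mc Q)=0$.

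A subsheaf of colength one in $\mc O(1/k)\oplus\mc O^{n-k}$ is trivial exactly when it does not contain $\mc O(1/k)$. Indeed, in that case it is an extension of $\mc O^{n-k}$ by $\mc O^k$. The excluded subsheaves form a linear subspace of codimension $k$ in the fiber of $\mc H$. The stalk of $\mc Q$ at this bundle therefore lies in degrees at most $-2k$.

Let $Z_k\subseteq\PP$ be the union of the rational linear subspaces of dimension $k-1$, with $Z_0$ empty. We have shown that $\mc H^{-j}(\mc Q)$ is supported on $Z_{\lfloor j/2\rfloor}$. The closed set $Z_k$ is the image of a $\PP^{k-1}$-bundle over a profinite set, by a proper map which is an isomorphism away from $Z_{k-1}$. By induction, $Z_k$ has cohomological dimension at most $2k-2$. Hence $H^{j-1}(\PP,\mc H^{-j}(\mc Q))=0$ for all $j$, and $H^{-1}(\PP,\mc Q)=0$.
\end{proof}

\subsection{The image of the transfer}

\begin{prop}\label{prop:lefschetz}
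The group $SL_n(\QQ_q)$ acts trivially on $h^{n-1}H^*(X(q^\infty))$. Consequently $SL_n(\FF_q)$ acts trivially on the image of
$$\theta\colon H^*(Y(q))\to H^*(Y'(q)).$$
\end{prop}

\begin{proof}
Choose a $\QQ_q$-rational point $i\colon x\to\PP$, and let $N\cong\QQ_q^{n-1}$ be the unipotent radical of its stabilizer. Let $\Sh_x$ and $X_x$ be the fibers of $\Sh$ and $X(q^\infty)$ over $x$.

By Theorem~\ref{thm:igusa}, $H^*(\Sh_x)$ is the stalk at $\mc O(1)\oplus\mc O^{n-1}$ of a complex on $\Bun$. An automorphism of this bundle acts on the stalk through its effect on the Harder--Narasimhan graded pieces \cite[Prop.~V.2.2]{FS}. So $N$ acts trivially on $H^*(\Sh_x)$. By the Hochschild--Serre spectral sequence, $N$ acts trivially on the quotients of a finite filtration of $H^j(X_x)$. Its image in the automorphisms of this $\Lambda$-module then has exponent a power of $p$. As $N$ is $p$-divisible, the image is trivial.

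Let $c\in H^*(X(q^\infty))$ and $\nu\in N$. We have seen that $\nu c-c$ vanishes on $X_x$. On the other hand, $h^{n-1}$ is, up to sign, the pullback of the cycle class of $x$. This class is a composite $\Lambda\to i_*\Lambda\to\Lambda[2n-2]$, so multiplication by $h^{n-1}$ factors through restriction to $X_x$. Hence $N$ acts trivially on the subrepresentation $h^{n-1}H^*(X(q^\infty))$. The conjugates of $N$ generate $SL_n(\QQ_q)$, which proves the first claim. The second follows because $H^*(X(q))$ injects into $H^*(X(q^\infty))$.
\end{proof}

\subsection{Removing the level}

Let $J_1,\ldots,J_{j+2}$ be definite groups, each a successor of the one before. Give them a common level, and let $Y_1,\ldots,Y_{j+2}$ be the associated spaces. The point of the next statement is that the chain of groups does not depend on $\mf q$.

\begin{prop}\label{prop:level}
Suppose that $j<2p$. Let $\mf q$ be an auxiliary place such that
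\begin{enumerate}
\item every $\Sigma$-unit of $F$ is a $p^m$th power modulo $\mf q$, and
\item $x_{i,\mf q}$ vanishes on $Y_{j+2}$ for $2\le i\le n$.
\end{enumerate}
If $c\in H^j(Y_1)$ vanishes on $Y_1(q)$, then $\theta^{j+1}c=0$ in $H^j(Y_{j+2})$.
\end{prop}

\begin{proof}
Put $\br K=GL_n(\FF_q)\times\FF_q^\times$, and let $\mc D$ be the bounded derived category of $\Lambda[\br K]$-modules. Let $\mc T$ consist of the complexes on whose cohomology $SL_n(\FF_q)$ acts trivially. It is a thick subcategory, because $SL_n(\FF_q)$ is perfect.

Let $M_t=\tau_{\le j}R\Gamma(Y_t(q))$. By Proposition~\ref{prop:lefschetz}, the transfers $M_t\to M_{t+1}$ induce maps on cohomology which vanish in the Verdier quotient $\mc D/\mc T$. In that quotient, $\tau_{\le i}M_t\to\tau_{\le i}M_{t+1}$ therefore factors through $\tau_{\le i-1}M_{t+1}$. It follows that $\theta^{j+1}$ vanishes in $\mc D/\mc T$, and so it factors in $\mc D$ as
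$$M_1\to P\to M_{j+2},\qquad P\in\mc T.$$
After truncating, we may assume that $P$ lies in degrees $0,\ldots,j$.

Let $c'\in H^j(\br K,P)$ be the image of $c\in H^j(\br K,M_1)$. By hypothesis, $c'$ maps to zero in $H^j(P)$. The complex $R\Gamma(Y_{j+2}(q))$ is the direct image of $\Lambda$ along $Y_{j+2}\to B\br K$. By adjunction, the map $H^j(\br K,P)\to H^j(Y_{j+2})$ factors through the pullback to $H^j(Y_{j+2},P)$. It is thus enough to show that $c'$ pulls back to zero on each component $B\Delta$ of $Y_{j+2}$.

The reduced norms and similitude norms of elements of $\Delta$ are $\Sigma$-units. By (1), the preimage $\Delta'\subseteq\Delta$ of $SL_n(\FF_q)$ has index prime to $p$, so we may restrict to $\Delta'$. By (2), the map $B\Delta'\to BSL_n(\FF_q)$ lifts to the space $\mc F$ of Lemma~\ref{lem:acyclic}. The cohomology sheaves of $P$ are constant on $\mc F$, and $j<2p$. That lemma then shows that restriction to a point, $H^j(\mc F,P)\to H^j(P)$, is injective. So $c'$ vanishes on $\mc F$, and hence on $B\Delta'$.
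\end{proof}

\section{Products of odd Chern classes}\label{sec:induction}

With the elements $\sigma_i$ of (\ref{eq:sigma}), define
$$b_k=p^{m-1}\,x_2(\sigma_2)\cdots x_k(\sigma_k)\in H^{k^2-1}(J(\QQ)).$$

\begin{thm}\label{thm:product}
Suppose that $2p>n(n-2)$. Then $b_k\ne0$ for every definite group $J$ and every $1\le k\le n$.
\end{thm}

The proof occupies this section. We have $b_1=p^{m-1}\ne0$. Let $k\ge2$, and assume that $b_{k-1}\ne0$ for all definite groups. Suppose, for a contradiction, that $b_k=0$ for some definite group $J_0$. Put
$$d=k^2-1,\qquad j=(k-1)^2-1,$$
so that $d-1=j+2(k-1)$ and $j<2p$. Let $g$ be the element given by Lemma~\ref{lem:g} for this $k$. The choices below are made in the order in which they appear.

\subsection{A linear functional}

Choose definite groups $J_1,\ldots,J_{j+2}$, with $J_{t+1}$ a successor of $J_t$ for $t\ge0$. Choose a common level, with $\Sigma$ so large that $b_{k-1}$ is nonzero on $Y_{j+2}$. Pick $\psi_0\colon H^j(Y_{j+2})\to\Lambda$ with $\psi_0(b_{k-1})\ne0$. Let $X$ be the stack which links $J_0$ to $J_1$ in Section~\ref{sec:inner}, and set
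\begin{align*}
H&=H^{d-1}(X_{\br F}),\\
H^\vee&=\Hom(H,\Lambda(1)),\\
\psi&=\psi_0\circ\theta^{j+1}\circ\GH_{k-1}\colon H\to\Lambda.
\end{align*}
No Galois invariance is asserted for $\psi$. By Lemma~\ref{lem:ordinary}, $g$ acts trivially on $H$.

\subsection{The place $\mf q$}

Let $\mc G_\Sigma$ be the Galois group of the maximal extension of $F$ unramified outside $\Sigma$. There are finitely many continuous cocycles $\mc G_\Sigma\to H$. Choose a finite Galois extension $L/\QQ$ with the following properties.
\begin{itemize}
\item It contains $F(\mu_{p^{m+1}})$ and the $p^m$th roots of all $\Sigma$-units.
\item The action on $H$, and all cocycles $\mc G_\Sigma\to H$, factor through $\mathrm{Gal}(L/F)$.
\item The homomorphisms $x_i(-)|_{Y_{j+2}}$, for $2\le i\le n$, vanish on $\mc G_L$.
\end{itemize}
By the Chebotarev density theorem, there is a prime $q\notin\Sigma$ with a Frobenius element $\Phi$ which agrees with $g$ on $L$. Let $\mf q$ be the corresponding place of $F$. It is auxiliary, since $g\in\mc N$ and $\lambda(g)\ne0$.

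The Kummer characters of $\Sigma$-units define positive quotients of $\mc N$. So do the homomorphisms $x_i(-)|_{Y_{j+2}}$, by Lemma~\ref{lem:chern}(1). They all vanish on $g$, and hence on $\Phi$. By Lemma~\ref{lem:chern}(2), the hypotheses of Proposition~\ref{prop:level} hold. We conclude that
\begin{equation}\label{eq:psi}
\psi\ \text{vanishes on the kernel of}\ H\to H^{d-1}(X(q)_{\br F}).
\end{equation}

\subsection{A dual class}

Write $\langle-,-\rangle_w$ for the local Tate pairing at a place $w$.

\begin{lem}\label{lem:gamma}
There is a class $\gamma\in H^1(F,H^\vee)$, unramified outside $\Sigma$ and $\mf q$, such that:
\begin{enumerate}
\item $\gamma$ is trivial at every place over $\Sigma$ other than $\mf p$;
\item $\langle\gamma,e\rangle_{\mf p}=\psi(e(g))$ for all $e\in H^1(F_{\mf p},H)$;
\item $\langle\gamma,e\rangle_{\mf q}=-\psi(e(\Phi))$ for all unramified $e\in H^1(F_{\mf q},H)$.
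\end{enumerate}
\end{lem}

\begin{proof}
Since $g$ and $\Phi$ act trivially on $H$, the formula $(e_w)\mapsto\psi(e_{\mf p}(g))-\psi(e_{\mf q}(\Phi))$ defines a functional on the subgroup
$$\bigoplus_{w|\Sigma}H^1(F_w,H)\oplus H^1_{\rm ur}(F_{\mf q},H)\ \subseteq\ \bigoplus_{w|\Sigma}H^1(F_w,H)\oplus H^1(F_{\mf q},H).$$
Consider the global classes unramified outside $\Sigma$ and $\mf q$. Those which land in the subgroup come from $\mc G_\Sigma$, and the functional kills them by the choice of $\Phi$. As $\Lambda$ is self-injective, the functional extends to the larger group so as to kill all of these global classes. By Poitou--Tate duality \cite[Thm.~I.4.10]{Mi}, the extension is given by pairing with a global class $\gamma$.
\end{proof}

\subsection{The cocycle}

Enlarge $L$ to a finite Galois extension $L'/\QQ$ such that $\gamma$ is inflated from $\mathrm{Gal}(L'/F)$ and the homomorphisms $x_i(-)|_{Y_0[1/q]}$ vanish on $\mc G_{L'}$. For $2\le i\le k$, choose distinct primes $v_i\notin\Sigma\cup\{q\}$, unramified in $L'$, with Frobenius elements $\Phi_i$ which agree with $\sigma_i$ on $L'$. The corresponding places $\mf v_i$ are auxiliary by (\ref{eq:sigma}). Lemma~\ref{lem:chern} gives
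\begin{equation}\label{eq:approx}
x_{i,\mf v_i}=x_i(\sigma_i)\quad\text{on $Y_0[1/q]$ and on $Y_{j+2}$}.
\end{equation}

Consider the class
$$\beta=p^{m-1}\,x_{2,\mf v_2}\cdots x_{k,\mf v_k}\in H^d\Bigl(\prod_iGL_n(\FF_{v_i})\Bigr).$$
It defines a coefficient complex $W$ by a triangle $\Lambda[d-1]\to W\to\Lambda\xrightarrow{\beta}\Lambda[d]$. There is an exact sequence of $\mc G_F$-modules
$$0\to H\to H^0(X_{\br F},W)\to H^0(X_{\br F}),$$
and a similar one at each level at $q$.

On $Y_0[1/q]$ we have $\beta=b_k=0$. Applying $\Dr$, we see that $\beta$ vanishes on $X[1/q]_{\br F}$. So the constant $1$ lifts to a class $y\in H^0(X[1/q]_{\br F},W)$. Restricting to $X$, we obtain a cocycle
$$e\colon\mc G_F\to H,\qquad e(\sigma)=\sigma y-y.$$
Up to sign, it represents the image of $\beta\in H^d(X)$ in the Hochschild--Serre spectral sequence. It is unramified outside $\Sigma$ and the primes $v_i$. In particular it is unramified at $\mf q$.

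To describe its ramification, put
$$R_i=p^{m-1}\,h^{i-1}\prod_{i'\ne i}x_{i',\mf v_{i'}}\in H.$$
This class is defined over $F$ with coefficients in $\Lambda(i-1)$. We may therefore view it as a map of $\mc G_F$-modules $R_i\colon\Lambda(1-i)\to H$, with dual $R_i^\vee\colon H^\vee\to\Lambda(i)$.

\begin{lem}\label{lem:local}$\quad$
\begin{enumerate}
\item $e(g)=0$.
\item $\psi(e(\Phi))=0$.
\item The value of $e$ on a generator of tame inertia at $\mf v_i$ is a unit multiple of $R_i$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is Lemma~\ref{lem:ordinary} for $W$. By Proposition~\ref{prop:frob}, $e(\Phi)$ vanishes in $H^0(X(q^\infty)_{\br F},W)$. It then vanishes in the subgroup $H^{d-1}(X(q)_{\br F})$, and (2) follows from (\ref{eq:psi}). The value in (3) is, up to a unit, the residue $\partial\beta$ at $\mf v_i$. Every factor of $\beta$ other than $x_{i,\mf v_i}$ extends over the integral model, so Lemma~\ref{lem:residue} applies.
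\end{proof}

\subsection{Reciprocity}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
Global class field theory gives $\sum_w\langle\gamma,e\rangle_w=0$. The terms over $\Sigma$ and the term at $\mf q$ vanish by Lemmas~\ref{lem:gamma} and \ref{lem:local}. Both classes are unramified at all other places, apart from the $\mf v_i$ and their conjugates $\mf v_i^c$.

In $\mathrm{Gal}(L'/\QQ)$, the element $\Phi_i$ lies in a decomposition group of $\mf p$. Conjugating, we see that a Frobenius element at $\mf v_i^c$ lies in a decomposition group of $\mf p^c$. The class $\gamma$ is trivial on that group by Lemma~\ref{lem:gamma}(1). So the term at $\mf v_i^c$ vanishes.

At $\mf v_i$ the class $\gamma$ is unramified, so the local term is, up to a unit, the pairing of $\gamma(\Phi_i)$ with the value of $e$ on inertia. By Lemma~\ref{lem:local}(3), it is a unit multiple of
$$(R_i^\vee\gamma)(\Phi_i)=(R_i^\vee\gamma)(\sigma_i).$$
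This depends only on the restriction of $R_i^\vee\gamma$ to $F_{\mf p}$. Lemma~\ref{lem:gamma}(2) gives
$$\langle R_i^\vee\gamma,\alpha_i\rangle_{\mf p}=\langle\gamma,R_i\alpha_i\rangle_{\mf p}=\alpha_i(g)\psi(R_i),$$
so that restriction is $\alpha_i(g)\psi(R_i)\gamma_i$. Since $\gamma_i(\sigma_i)$ is a unit, the term at $\mf v_i$ is a unit multiple of $\alpha_i(g)\psi(R_i)$.

By the choice of $g$, only the term at $\mf v_k$ remains, and we obtain $\psi(R_k)=0$. But (\ref{eq:linear}) and (\ref{eq:approx}) give
$$\psi(R_k)=\psi_0\bigl(p^{m-1}x_{2,\mf v_2}\cdots x_{k-1,\mf v_{k-1}}\bigr)=\psi_0(b_{k-1})\ne0.$$
This contradiction completes the induction.
\end{proof}

\section{$K(n)$-local splittings}\label{sec:Kn}

We return to the notation of the introduction. The quasi-similitudes of a height $n$ point form a definite group $J$, and $\Gamma$ consists of the elements of $J(\QQ)$ which have similitude norm one and are units at $p$ \cite[Sec.~14.1]{BL}. The group $\Gamma$ is the union of the groups $\Gamma(K^{p,S})$ for finite $S$.

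\subsection{The cohomology of the stabilizer group}

\begin{thm}\label{thm:coh}
Suppose that $p>2n$ and $2p>n(n-2)$. For each $m$ there is a finite set $S_m$ such that, for all $S\supseteq S_m$, the restriction
$$H^*_c(\MS_n,M)\to H^*(\Gamma(K^{p,S}),M)$$
has a left inverse which is natural in the discrete $\ZZ/p^m[\MS_n]$-module $M$.
\end{thm}

\begin{proof}
The group $J^1(\QQ_p)$ is the kernel $\MS_n^1$ of the reduced norm on $\MS_n$. In particular $J^1(\QQ)\subset\Gamma$. As $p-1>n$, the groups $\MS_n$ and $\MS_n^1$ have no $p$-torsion. By the theorems of Lazard and Serre, they are orientable Poincar\'e duality groups at $p$, of dimensions $n^2$ and $n^2-1$ (see \cite{SW}).

The map $F^\times\times J^1(\QQ)\to J(\QQ)$ has kernel killed by $n$. Its image is normal, and the quotient is abelian and killed by $n$, because $x^n/\Nrd(x)$ lies in $J^1(\QQ)$ for all $x\in J(\QQ)$. So the map is injective on cohomology. By Theorem~\ref{thm:product} and Lemma~\ref{lem:chern}(4), $b_n$ is nonzero on $J^1(\QQ)$. By Lemma~\ref{lem:chern}(3), it is the restriction of $p^{m-1}$ times a continuous class. Hence
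$$\Lambda\cong H_c^{n^2-1}(\MS_n^1)\to H^{n^2-1}(J^1(\QQ))$$
is injective.

Choose $t\in\mc O_F$ congruent to $1+p$ modulo $u^2$ and to $1$ modulo $\mf p^2$. Then $t/t^c$ is central in $\Gamma$ and topologically generates $1+p\ZZ_p\subset\MS_n$. The subgroup $(1+p\ZZ_p)\times\MS_n^1$ has index $p-1$. The K\"unneth formula now shows that $H^{n^2}_c(\MS_n)\to H^{n^2}(\Gamma)$ is injective.

Dually, some $z\in H_{n^2}(\Gamma,\Lambda)$ maps to the fundamental class of $\MS_n$. This class comes from $\Gamma(K^{p,S_m})$ for a finite set $S_m$. Let $\Gamma'=\Gamma(K^{p,S})$ with $S\supseteq S_m$. For finite $M$, the composite
$$H^s_c(\MS_n,M)\to H^s(\Gamma',M)\xrightarrow{\cap z}H_{n^2-s}(\Gamma',M)\to H_{n^2-s}(\MS_n,M)$$
is the Poincar\'e duality isomorphism. This gives the left inverse. The first and third terms commute with filtered colimits, so the left inverse extends to all discrete $M$.
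\end{proof}

\subsection{The retraction}

Smash products below are taken in the $K(n)$-local category.

\begin{lem}\label{lem:sparse}
Suppose that $p>2n$ and $2p>n^2+1$. Let $\Gamma'=\Gamma(K^{p,S})$ with $S\supseteq S_m$. Let $V$ be the smash product of an invertible $K(n)$-local spectrum with a generalized Moore spectrum $M(p^m,v_1^{i_1},\ldots,v_{n-1}^{i_{n-1}})$. Then
$$\pi_*V\to\pi_*(V\wedge E_n^{h\Gamma'})$$
is injective.
\end{lem}

\begin{proof}
Since $V$ is dualizable, the target is $\pi_*(V\wedge E_n)^{h\Gamma'}$. The map of homotopy fixed point spectral sequences is given on $E_2$-terms by the restriction
$$H^s_c(\MS_n,(E_n)_tV)^{Gal}\to H^s(\Gamma',(E_n)_tV).$$
This is injective by Theorem~\ref{thm:coh}, and its source vanishes for $s>n^2$.

The central subgroup $\mu_{p-1}\subset\MS_n$ commutes with $\Gamma'$, so it acts on the target spectral sequence. The $(E_n)_*$-module $(E_n)_*V$ is cyclic. Hence $\mu_{p-1}$ acts on each nonzero $(E_n)_tV$ by a character, and two of these characters agree only when the degrees are congruent modulo $2p-2$. It follows that $d_r=0$ in the target for $2\le r\le2p-2$.

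A nonzero element of $\pi_*V$ is detected in some filtration $s\le n^2\le2p-2$. The image of the detecting class is nonzero on $E_2$. It could only be hit by a differential $d_r$ with $r\le s$, so it is never hit.
\end{proof}

\begin{thm}\label{thm:retract}
Suppose that $p>2n$ and $2p>n^2+1$. Then the unit $\Sph\to(Q_U)_{K(n)}$ admits a retraction. For $S\supseteq S_m$, so does
$$\Sph/p^m\to Q_U(K^{p,S})_{K(n)}/p^m.$$
\end{thm}

\begin{proof}
By (\ref{eq:BL}), there is a unital map from $Q_U(K^{p,S})_{K(n)}$ to $R=E_n^{h\Gamma(K^{p,S})}$. It suffices to construct the retractions for $R$.

Let $M_n$ denote the monochromatic layer, and let $I_n$ be the Brown--Comenetz dual of $M_nS^0$. The spectrum $I_n$ is $K(n)$-locally invertible \cite[Sec.~10]{HS}. For $K(n)$-local $Z$ there are therefore natural isomorphisms
\begin{equation}\label{eq:dual}
[Z,\Sph]\cong[I_n\wedge Z,I_n]\cong\Hom(\pi_0M_n(I_n\wedge Z),\QQ/\ZZ).
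\end{equation}
The functor $M_n$ is a filtered colimit of smash products with desuspended generalized Moore spectra.

Suppose that $S$ contains all primes other than $p$. Then Lemma~\ref{lem:sparse} holds for every $m$, and so $\pi_0M_nI_n\to\pi_0M_n(I_n\wedge R)$ is injective. By (\ref{eq:dual}), the map $[R,\Sph]\to[\Sph,\Sph]$ is onto. A preimage of the identity is a retraction.

Now suppose only that $S\supseteq S_m$. The functor $M_n(-/p^m)$ is a similar colimit, using only Moore spectra whose first entry is $p^m$. Apply (\ref{eq:dual}) to $\Sigma^{-1}\Sph/p^m$ and $\Sigma^{-1}R/p^m$. We find that the reduction $\Sph\to\Sph/p^m$ extends over $R$. Smash the extension with $S^0/p^m$ and compose with a unital multiplication on $S^0/p^m$, which exists because $p$ is odd. The result is the required retraction.
\end{proof}

\subsection{Finite sets of primes}

The passage to infinitely many primes in Theorem~\ref{thm:retract} cannot be avoided.

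\begin{prop}\label{prop:finite}
If $S$ is finite, then $\Sph\to Q_U(K^{p,S})_{K(n)}$ is not injective on $\pi_{-3}$.
\end{prop}

\begin{proof}
The unit factors through the spectrum for any larger set. We may thus assume that $S$ contains four primes at which $F$ and $D$ split.

Barthel, Schlank, Stapleton and Weinstein \cite{BSSW} show that the constants in $(E_n)_0$ induce an isomorphism $H^*_c(\MS_n,\QQ_p)\cong\pi_{-*}\Sph\otimes\QQ$. This is an exterior algebra on classes of degrees $1,3,\ldots,2n-1$. So there is an element $\zeta\in\pi_{-3}\Sph$ of infinite order, detected rationally by a class $x\in H^3_c(\MS_n,\ZZ_p)$ which is inflated from the quotient by the center.

Let $\Gamma'$ be one of the groups in (\ref{eq:BL}). It contains the product of $\Gamma'\cap F^\times$ and $\Gamma'\cap J^1(\QQ)$ with finite index. The second factor is an irreducible cocompact lattice in $J^1(\AF_S)$, a group of rank at least four. Its third rational cohomology vanishes by the theorem of Garland and Casselman \cite[Ch.~XIII]{BW}. Hence $x$ is torsion on $\Gamma'$.

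The homotopy fixed point spectral sequence for $E_n^{h\Gamma'}$ has finitely many nonzero lines, since $\Gamma'$ acts on a building with finite stabilizers of order prime to $p$. Its terms with $t\ne0$ are torsion, since $\Gamma'$ has a central element of infinite order. So $\zeta$ is torsion in $\pi_{-3}E_n^{h\Gamma'}$.

Finally, the finite product $\prod E_n^{h\Gamma'}$ is the base change of $Q_U(K^{p,S})_{K(n)}$ to $W(\br\FF_p)$ \cite[Secs.~14.4, 14.5]{BL}, and so contains it as a retract. A nonzero multiple of $\zeta$ therefore maps to zero.
\end{proof}

\begin{thebibliography}{DHKZ}

\bibitem[BSSW]{BSSW} T.~Barthel, T.~Schlank, N.~Stapleton and J.~Weinstein, \emph{On the rationalization of the $K(n)$-local sphere}, arXiv:2402.00960.

\bibitem[B1]{B1} M.~Behrens, \emph{A modular description of the $K(2)$-local sphere at the prime $3$}, Topology \textbf{45} (2006).

\bibitem[B2]{B2} M.~Behrens, \emph{Congruences between modular forms given by the divided $\beta$ family in homotopy theory}, Geom. Topol. \textbf{13} (2009).

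\bibitem[BL]{BL} M.~Behrens and T.~Lawson, \emph{Topological automorphic forms}, Mem. Amer. Math. Soc. \textbf{204} (2010), no.~958.

\bibitem[BW]{BW} A.~Borel and N.~Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem[Cl]{Cl} L.~Clozel, \emph{Repr\'esentations galoisiennes associ\'ees aux repr\'esentations automorphes autoduales de $GL(n)$}, Publ. Math. IH\'ES \textbf{73} (1991).

\bibitem[CDN]{CDN} P.~Colmez, G.~Dospinescu and W.~Nizio\l, \emph{Integral $p$-adic \'etale cohomology of Drinfeld symmetric spaces}, Duke Math. J. \textbf{170} (2021).

\bibitem[DHKZ]{DHKZ} P.~Daniels, P.~van Hoften, D.~Kim and M.~Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties}, arXiv:2408.01348.

\bibitem[Da]{Dat} J.-F.~Dat, \emph{A geometric interpretation of the nilpotent part of local Langlands correspondence modulo $\ell$}, arXiv:1108.0808.

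\bibitem[DH]{DH} E.~Devinatz and M.~Hopkins, \emph{Homotopy fixed point spectra for closed subgroups of the Morava stabilizer groups}, Topology \textbf{43} (2004).

\bibitem[FS]{FS} L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[GH]{GH} B.~Gross and M.~Hopkins, \emph{Equivariant vector bundles on the Lubin--Tate moduli space}, Contemp. Math. \textbf{158} (1994).

\bibitem[HS]{HS} M.~Hovey and N.~Strickland, \emph{Morava $K$-theories and localisation}, Mem. Amer. Math. Soc. \textbf{139} (1999), no.~666.

\bibitem[Ih]{Ih} Y.~Ihara, \emph{On modular curves over finite fields}, in: Discrete subgroups of Lie groups and applications to moduli, Oxford Univ. Press, 1975.

\bibitem[La]{Lau} E.~Lau, \emph{Smoothness of the truncated display functor}, J. Amer. Math. Soc. \textbf{26} (2013).

\bibitem[Mi]{Mi} J.~Milne, \emph{Arithmetic duality theorems}, 2nd ed., 2006.

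\bibitem[Na]{Na} N.~Naumann, \emph{Arithmetically defined dense subgroups of Morava stabilizer groups}, Compos. Math. \textbf{144} (2008).

\bibitem[PP]{PP} A.~Petrov and L.~Pan, \emph{Characteristic classes of $p$-adic local systems}, announced work.

\bibitem[Qu]{Qu} D.~Quillen, \emph{On the cohomology and $K$-theory of the general linear groups over a finite field}, Ann. of Math. \textbf{96} (1972).

\bibitem[RZ]{RZ} M.~Rapoport and T.~Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141, 1996.

\bibitem[Ri]{Ri} K.~Ribet, \emph{On modular representations of $\mathrm{Gal}(\br\QQ/\QQ)$ arising from modular forms}, Invent. Math. \textbf{100} (1990).

\bibitem[Sc]{Sch} P.~Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.

\bibitem[So]{So} C.~Soul\'e, \emph{$K$-th\'eorie des anneaux d'entiers de corps de nombres et cohomologie \'etale}, Invent. Math. \textbf{55} (1979).

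\bibitem[SW]{SW} P.~Symonds and T.~Weigel, \emph{Cohomology of $p$-adic analytic groups}, in: New horizons in pro-$p$ groups, Birkh\"auser, 2000.

\bibitem[Va]{Va} Y.~Varshavsky, \emph{$p$-adic uniformization of unitary Shimura varieties}, Publ. Math. IH\'ES \textbf{87} (1998).

\bibitem[Ve]{Ve} A.~Venkatesh, \emph{Derived Hecke algebra and cohomology of arithmetic groups}, Forum Math. Pi \textbf{7} (2019).

\bibitem[Zh]{Zh} M.~Zhang, \emph{A PEL-type Igusa stack and the $p$-adic geometry of Shimura varieties}, arXiv:2309.05152.

\end{thebibliography}

\end{document}
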